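\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\fold}{fold}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}

\title{U-NL: Minimax Covariance Matrix Estimation under Bounded Kurtosis based on Nonlinear Shrinkage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact limiting minimax risk for estimating a large covariance matrix with a given spectrum, assuming only that every linear combination of the variables has kurtosis at most $3\kappa$. It equals the risk of oracle nonlinear shrinkage on a Gaussian sample of size $n/\kappa$. This holds for $p<n$ and $p>n$, and for Frobenius, Stein and portfolio losses. One polynomial-time estimator attains the bound without knowing $\kappa$ or the spectrum, even when $o(n)$ observations are corrupted. In contrast, on multivariate $t$ data every function of the sample covariance matrix can miss the bound by an arbitrarily large factor.
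\end{abstract}

\section{Introduction}

A covariance matrix is hard to estimate when (1)~the dimension $p$ is comparable to the sample size $n$, and when (2)~the data have heavy tails. Each difficulty has a well-developed theory.

For (1), if no structure is imposed, the standard remedy is to keep the sample eigenvectors and adjust the eigenvalues, as proposed by Stein (1986). Linear shrinkage (Ledoit and Wolf, 2004) and nonlinear shrinkage (Ledoit and Wolf, 2012, 2018, 2022) are of this form. The latter comes with an exact optimality theory. That theory rests on the formula of Ledoit and P\'ech\'e (2011), which treats observations that are linear images of vectors with independent entries. For (2), the usual assumption is a bound on the kurtosis of all linear combinations, also called $L_4$--$L_2$ norm equivalence. Under it, Mendelson and Zhivotovskiy (2020), Abdalla and Zhivotovskiy (2022) and Oliveira and Rico (2024) obtain Gaussian rates in operator norm, up to constant factors.

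Work on both difficulties together has mostly used elliptical distributions and the estimator of Tyler (1987). Couillet and McKay (2014) analyze its combination with linear shrinkage. Hediger, N\"af and Wolf (2022) combine it with nonlinear shrinkage, and their R-NL estimator leaves Stein's class and performs very well in simulations. More recent results for elliptical data are due to Karamikabir and Arashi (2026) and Elmerraji, Spall and D\'iaz (2026).

Three questions are left open by this literature. First, what is the best possible risk under heavy tails? When $p/n\to c>0$ the risk does not vanish, so a bound up to a constant factor cannot separate nonlinear shrinkage from the sample covariance matrix. Second, do the gains of nonlinear shrinkage survive without ellipticity or independent entries? The Mar\v{c}enko--Pastur equation, from which the shrinkage formula is derived, then fails in general. Third, is it necessary to leave Stein's class? We answer all three. Let $R(H,\gamma)$ be the limiting loss of oracle nonlinear shrinkage for Gaussian data with population spectrum $H$ and concentration ratio $\gamma$. Let $\cP$ be the class of \emph{all} distributions with that spectrum and with kurtosis at most $3\kappa$ in every direction. We prove that
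\begin{equation}\label{main}
\lim_{p/n\to c}\ \inf_{\hat\Sigma}\ \sup_{P\in\cP}\ \E_P\,\mathrm{Loss}(\hat\Sigma,\Sigma)=R(H,\kappa c).
\end{equation}
In words, heavy tails divide the sample size by $\kappa$ and cost nothing else. The estimator that attains \eqref{main} is built from matrix-valued $U$-statistics, so we call it U-NL. It (i)~needs neither $\kappa$ nor $H$; (ii)~allows any $c>0$ and an unknown mean; (iii)~tolerates $o(n)$ adversarial outliers; and (iv)~is rotation-equivariant.

Section~\ref{sec:cont} relates these results to earlier work, and Section~\ref{sec:ex} explains the idea through examples. Section~\ref{sec:method} constructs the estimator and proves \eqref{main}. Section~\ref{sec:stein} shows that Stein's class cannot attain it.

\subsection{Contributions}\label{sec:cont}

Theorems~\ref{thm:upper} and~\ref{thm:lower} give \eqref{main}. They solve a minimax problem in the spirit of Huber (1964), separately for each spectrum, and identify a least favorable distribution. For $\kappa=1$ they say that the Gaussian is least favorable among all distributions with kurtosis at most $3$. We know of no earlier exact minimax result of this kind for large covariance matrices. Corollary~\ref{cor:ell} deduces that the full Gaussian performance is attainable for elliptical data with no moments at all. Theorem~\ref{thm:stein} confirms that Hediger et al.\ (2022) had to leave Stein's class.

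Several ingredients have precedents. Kong and Valiant (2017) estimate spectral moments by the traces of $U$-statistics like ours. Ding, Hopkins and Steurer (2020) use self-avoiding walks, a related device, to recover a rank-one spike from heavy-tailed noise. Polynomial approximations to optimal shrinkage appear in Semerjian (2024) and Bodnar, Derumigny and Parolya (2026). Lemma~\ref{lem:SB} is a Wishart counterpart of the free Segal--Bargmann isometry of Biane (1997). The link between the Gaussian oracle and the Bayes rule for a Haar prior is discussed by Bun, Bouchaud and Potters (2017) and Yekutieli et al.\ (2026); we prove the form we need without regularity conditions on $H$.

The main new step is Lemma~\ref{lem:peel}. It shows that the kurtosis bound controls every term in the variance of our statistics by its Gaussian value at concentration $\kappa c$, with no loss in the constant.

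\begin{table}[ht]
\centering
\caption{Notation}
\begin{tabular}{l|l}
Symbol & Description\\ \hline
$\Sigma$, $S$ & population and sample covariance matrices\\
$H_p$, $H$ & spectral distribution of $\Sigma$ and its limit\\
$\|A\|$, $\|A\|_F$ & operator and Frobenius norms\\
$\langle A,A'\rangle_w$, $\|A\|_w$ & $p^{-1}\Tr(w(\Sigma)AA'^\top)$ and its norm, for a function $w\ge0$\\
$(m)_k$ & $m(m-1)\cdots(m-k+1)$\\
$q[U]$ & unbiased estimator of $q(\Sigma)$, for a polynomial $q$\\
$(\lambda,\tau)$ & limiting pair of sample and population eigenvalues\\
$C$ & a constant independent of $n$ and $p$
\end{tabular}
\end{table}

\section{Motivational Example}\label{sec:ex}

Suppose that each observation is $N(0,\kappa\Sigma)$ with probability $1/\kappa$ and zero otherwise. We call this law the \emph{thinned Gaussian}. Its covariance matrix is $\Sigma$ and its kurtosis is $3\kappa$ in every direction. Only about $n/\kappa$ observations carry information, so one cannot hope to beat $R(H,\kappa c)$. The difficult part of \eqref{main} is that no other distribution is worse.

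Methods of Tyler's type cannot show this. Take two covariance matrices $\Sigma_1\neq\Sigma_2$ of trace $p$, and consider
\[
\tfrac12N(0,2\Sigma_1)+\tfrac12N(0,\eps\Sigma_2)\qquad\text{and}\qquad \tfrac12N(0,\eps\Sigma_1)+\tfrac12N(0,2\Sigma_2).
\]
Both mixtures have kurtosis at most $6$, and their covariance matrices tend to $\Sigma_1$ and $\Sigma_2$ as $\eps\to0$. Yet $Y/\|Y\|$ has the same law under both. An estimator that uses only these directions cannot tell the two apart at any sample size.

Ordinary nonlinear shrinkage has a different problem, which is already visible for the function $x^2$. For centered data,
\[
\E S^2=(1-1/n)\Sigma^2+n^{-1}\E\big[\|Y\|^2YY^\top\big].
\]
The last term is of order one. For Gaussian data it is nearly a multiple of $\Sigma$, which the shrinkage formula accounts for. In general it is an unknown matrix, and higher powers of $S$ involve moments that need not exist. Now split the sample in two halves with covariance matrices $S_1,S_2$. The matrix $(S_1S_2+S_2S_1)/2$ has mean $\Sigma^2$ under \emph{every} distribution, and its variance involves only fourth moments. We carry out nonlinear shrinkage with such products in place of the powers of $S$.

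\section{Methodology}\label{sec:method}

Let $\mathbb Y=\{Y_1,\dots,Y_n\}$ be i.i.d.\ in $\R^p$ with mean $\mu$ and covariance matrix $\Sigma$. For $\kappa\ge1$ and a list $\Lambda_p$ of $p$ eigenvalues, let $\cP(\Lambda_p,\kappa)$ consist of all laws for which $\Sigma$ has spectrum $\Lambda_p$ and
\begin{equation}\label{kurt}
\E\langle Y-\mu,u\rangle^4\le3\kappa\,(u^\top\Sigma u)^2\qquad\text{for all }u\in\R^p.
\end{equation}
We use the customary large-dimensional framework.
\begin{itemize}
\item[(A)] $p/n\to c\in(0,\infty)$, the entries of $\Lambda_p$ lie in a fixed interval $[\tau_-,\tau_+]\subset(0,\infty)$, and their empirical distribution $H_p$ converges weakly to $H$.
\end{itemize}

A loss is specified by two functions. The first is $f(t)=t$ or $f(t)=1/t$, and we write $A=f(\hat\Sigma)$ and $B=f(\Sigma)$. The second is a function $\phi$ on $(0,\infty)$ with
\begin{equation}\label{phi}
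\phi''(x)=\omega_\infty+\int_{[0,\infty)}\frac{\omega(ds)}{(x+s)^3}\in(0,\infty),
\end{equation}
where $\omega_\infty\ge0$ and $\omega$ is a nonnegative measure. Put $d(x,y)=\phi(y)-\phi(x)-\phi'(x)(y-x)\ge0$. If $A$ and $B$ have eigenpairs $(\alpha_i,u_i)$ and $(\beta_j,v_j)$, the loss is
\begin{equation}\label{loss}
L(A,B)=\frac1p\Tr\big[\phi(B)-\phi(A)-\phi'(A)(B-A)\big]=\frac1p\sum_{i,j}d(\alpha_i,\beta_j)\langle u_i,v_j\rangle^2 .
\end{equation}
The standard losses are special cases:
\begin{center}
\begin{tabular}{l|c|c|l}
Loss & $\phi(x)$ & $f(t)$ & $p\,L$\\ \hline
Frobenius & $x^2$ & $t$ & $\|\hat\Sigma-\Sigma\|_F^2$\\
Inverse Frobenius & $x^2$ & $1/t$ & $\|\hat\Sigma^{-1}-\Sigma^{-1}\|_F^2$\\
Stein & $-\log x$ & $1/t$ & $\Tr(\hat\Sigma\Sigma^{-1})-\log\det(\hat\Sigma\Sigma^{-1})-p$\\
Inverse Stein & $-\log x$ & $t$ & $\Tr(\hat\Sigma^{-1}\Sigma)-\log\det(\hat\Sigma^{-1}\Sigma)-p$\\
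Portfolio & $1/x$ & $t$ & $\Tr[\Sigma(\hat\Sigma^{-1}-\Sigma^{-1})^2]$
\end{tabular}
\end{center}
The last loss is proportional to the shortfall in mean--variance utility of the Markowitz portfolio based on $\hat\Sigma$, averaged over the direction of the vector of expected returns.

To define the benchmark, take $n'$ observations from $N(0,\Sigma)$ with $p/n'\to\gamma$. Let $(\lambda_i,u_i)$ and $(\tau_j,v_j)$ be the eigenpairs of $S$ and $\Sigma$, and let $\Phi_p$ put mass $\langle u_i,v_j\rangle^2/p$ at $(\lambda_i,\tau_j)$. Ledoit and P\'ech\'e (2011, Theorems 1.2 and 1.3 of the arXiv version) show that $\Phi_p$ converges weakly, almost surely, to the law of a bounded pair $(\lambda,\tau)$. This pair satisfies $\tau\sim H$ and, for non-real $z$,
\begin{equation}\label{LP}
\E\Big[\frac1{z-\lambda}\,\Big|\,\tau\Big]=\frac1{z-\tau\chi(z)},\qquad \chi(z):=1-\gamma+\gamma\,\E\frac z{z-\lambda}.
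\end{equation}
The oracle shrinkage function and its risk are
\begin{equation}\label{R}
\delta(\lambda):=\E[f(\tau)\mid\lambda],\qquad R(H,\gamma):=\E\,d(\delta(\lambda),f(\tau))=\min_g\E\,d(g(\lambda),f(\tau)).
\end{equation}
For $f(t)=t$, $\gamma\ne1$ and $\lambda>0$ this is the familiar formula $\delta(\lambda)=\lambda/|\chi(\lambda+i0)|^2$.

\subsection{Unbiased Nonlinear Shrinkage}

Take $m$ disjoint blocks of $n_1$ observations each. Let $S_b$ be the average of $Y_tY_t^\top$ over block $b$. Set $U_0=I$ and, for $1\le k\le m$,
\[
U_k:=\frac1{(m)_k}\sum_{b_1,\dots,b_k\text{ distinct}}S_{b_1}S_{b_2}\cdots S_{b_k}.
\]
These matrices are symmetric. For a polynomial $q(t)=\sum_ka_kt^k$ of degree at most $m$, put $q[U]:=\sum_ka_kU_k$. In this subsection the data are centered; Section~\ref{sec:adapt} removes this restriction.

We use \eqref{kurt} only through two consequences for $x=Y-\mu$:
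\begin{itemize}
\item[(K1)] $\E\langle x,u\rangle^4\le C_0\|u\|^4$ for all $u$;
\item[(K2)] $\E(x^\top Mx)^2\le\kappa(\Tr M\Sigma)^2+o(p^2)$, uniformly over $0\preceq M\preceq I$.
\end{itemize}
The first is immediate. For the second, average \eqref{kurt} over $u\sim N(0,M)$. The factors $3$ cancel, leaving
\[
\E(x^\top Mx)^2\le\kappa\big[(\Tr M\Sigma)^2+2\Tr(M\Sigma M\Sigma)\big].
\]
By Cauchy--Schwarz, (K2) implies
\begin{equation}\label{prod}
\E\big[(x^\top Mx)(x^\top M'x)\big]\le\kappa\Tr(M\Sigma)\Tr(M'\Sigma)+o(p^2),\qquad 0\preceq M,M'\preceq I.
\end{equation}
All error terms below are uniform over the laws satisfying (K1) and (K2) with a given constant and a given remainder. Let $x_1,x_2,\dots$ be independent copies of $x$, and $Z_l:=x_lx_l^\top$.

\begin{lemma}\label{lem:graph}
Assume (K1), and let $M,M_l,M_l'$ be deterministic matrices of norm at most one. Then $\|\E[Z_1MZ_1]\|\le C_0p$. Moreover, for every permutation $\sigma$ of $\{1,\dots,j\}$,
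\[
\frac1p\,\E\Tr\Big[M_0Z_1M_1\cdots Z_jM_j\,\big(M_0'Z_{\sigma(1)}M_1'\cdots Z_{\sigma(j)}M_j'\big)^\top\Big]
\]
is $O(p^j)$, and it is $O(p^{j-1/2})$ unless $\sigma$ is the identity.
\end{lemma}

\begin{proof}
By (K1) and Minkowski's inequality, $\E\|x\|^4\le C_0p^2$. Hence
\[
\E(x_1^\top Mx_1)^2\le C_0p^2,\qquad \E(x_1^\top Mx_2)^4\le C_0\E\|Mx_2\|^4\le C_0^2p^2 .
\]
The first claim follows from H\"older's inequality applied to $\E[(x^\top Mx)\langle x,u\rangle\langle x,v\rangle]$.

The trace is a product of $2j$ bilinear forms, one for each adjacent pair in the cyclic word $1,\dots,j,\sigma(j),\dots,\sigma(1)$. Call a factor a loop if its two indices agree. There is one loop if $\sigma(1)=1$, one if $\sigma(j)=j$, and there are no others.

The inequality of Finner (1992) states that $\E\prod_e|h_e|\le\prod_e(\E|h_e|^{r_e})^{1/r_e}$ for functions of independent variables, provided that for each variable the numbers $1/r_e$ of the factors involving it sum to at most one. Each $x_l$ occurs four times in our product. We may therefore take $r_e=2$ for loops and $r_e=4$ otherwise. With $l\le2$ loops, the normalized expectation is $O(p^{j-1+l/2})$.

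This proves the first bound, and the second when $\sigma(1)\ne1$. If $\sigma(1)=1$, cyclicity of the trace shows that $x_1$ enters only through a factor $Z_1MZ_1$. Integrating it out costs $C_0p$ and leaves an expression of the same form with $j-1$ variables. Induction completes the proof.
\end{proof}

For a polynomial $Q(t_0,\dots,t_j)$, define $Q[Z_1,\dots,Z_j]$ by extending linearly the assignment
\[
t_0^{i_0}\cdots t_j^{i_j}\ \longmapsto\ \Sigma^{i_0}Z_1\Sigma^{i_1}\cdots Z_j\Sigma^{i_j}.
\]

\begin{lemma}\label{lem:peel}
Assume (A), (K1) and (K2), and let $w\ge0$ be continuous. Uniformly over polynomials $Q$ of bounded degree and coefficients,
\[
\E\|Q[Z_1,\dots,Z_j]\|_w^2\le(\kappa p)^j\int w(t_0)\,Q(t_0,\dots,t_j)^2\prod_{l=1}^jt_{l-1}t_l\;dH_p^{\otimes(j+1)}+o(p^j).
\]
\end{lemma}

\begin{proof}
For $j=0$ there is equality. Let $j\ge1$, and let $\Pi_t$ be the projection on the eigenspace of $\Sigma$ with eigenvalue $t$. Put
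\[
T(t):=Q(t,\cdot)[Z_2,\dots,Z_j],\qquad \Gamma(t):=\E[T(t)T(t)^\top]\succeq0 .
\]
Since $Q[Z_1,\dots,Z_j]=\sum_t\Pi_tZ_1T(t)$,
\[
p\,\E\|Q[Z_1,\dots,Z_j]\|_w^2=\sum_tw(t)\,\E\big[(x^\top\Pi_tx)(x^\top\Gamma(t)x)\big].
\]
The matrix $\Gamma(t)$ is a polynomial in $t$. Integrating out $Z_j,\dots,Z_2$ in turn, the first claim of Lemma~\ref{lem:graph} shows that its coefficients have norm $O(p^{j-1})$.

Fix $\eps>0$ and cut $[\tau_-,\tau_+]$ into finitely many intervals on which $w(t)\Gamma(t)$ varies by at most $\eps p^{j-1}$ in norm. Freezing $w\Gamma$ on each interval changes the sum by at most $\eps p^{j-1}\E\|x\|^4\le C_0\eps p^{j+1}$. Apply \eqref{prod} once for each interval, with $M$ the corresponding spectral projection and $M'$ the normalized frozen value. Unfreezing and letting $\eps\to0$ bounds the sum by
\[
\kappa\sum_tw(t)\,t\Tr(\Pi_t)\Tr(\Sigma\Gamma(t))+o(p^{j+1}).
\]
Finally, $\Tr(\Sigma\Gamma(t))=p\,\E\|T(t)\|_{w_1}^2$ with $w_1(t_1)=t_1$. The induction hypothesis, applied to $Q(t,\cdot)$ and $w_1$, gives the claim.
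\end{proof}

The $j$th divided difference of $q$ is $q^{[j]}(t_0,\dots,t_j)=\sum_ka_k\sum_{i_0+\dots+i_j=k-j}t_0^{i_0}\cdots t_j^{i_j}$. Define
\[
V_j^q(t_0):=\int q^{[j]}(t_0,\dots,t_j)^2\prod_{l=1}^jt_{l-1}t_l\;dH(t_1)\cdots dH(t_j).
\]

\begin{lemma}\label{lem:risk}
Under (K1), $\E\,q[U]=q(\Sigma)$, and $p^{-1}\E\|q[U]\|_F^2\le C$ as long as $p/n_1$ is bounded. If also (A) and (K2) hold and $n_1=\lfloor n/(m+1)\rfloor$, then for all continuous $w\ge0$ and $h$,
\[
\E\|q[U]-h(\Sigma)\|_w^2\le\int w\Big[(q-h)^2+\sum_{j=1}^{\deg q}\frac{(m+1)^j}{(m)_j}(\kappa c)^jV_j^q\Big]dH+o(1).
\]
\end{lemma}

\begin{proof}
Write $S_b=\Sigma+E_b$ and expand. This gives the decomposition of Hoeffding (1948),
\[
q[U]=q(\Sigma)+\sum_{j\ge1}\frac1{(m)_j}\sum_{b_1,\dots,b_j\text{ distinct}}q^{[j]}[E_{b_1},\dots,E_{b_j}].
\]
The $E_b$ are independent and centered, so terms with different index sets are uncorrelated. Thus
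\[
\E\|q[U]-q(\Sigma)\|_w^2=\sum_{j\ge1}\frac1{(m)_j}\sum_\sigma\E\big\langle q^{[j]}[E_1,\dots,E_j],\,q^{[j]}[E_{\sigma(1)},\dots,E_{\sigma(j)}]\big\rangle_w .
\]
Each expectation is linear in each of the tensors $\E[E_b\otimes E_b]=n_1^{-1}(\E[Z_b\otimes Z_b]-\Sigma\otimes\Sigma)$. Multiply these out and apply Lemma~\ref{lem:graph}. A term containing some $\Sigma\otimes\Sigma$ has fewer than $j$ variables and is $O(p^{j-1}/n_1^j)$. Among the other terms, those with $\sigma\neq\mathrm{id}$ are $O(p^{j-1/2}/n_1^j)$. What remains is $n_1^{-j}\E\|q^{[j]}[Z_1,\dots,Z_j]\|_w^2$. This is bounded by Lemma~\ref{lem:graph}, and Lemma~\ref{lem:peel} gives the stated limit.
\end{proof}

The next lemma recognizes this bound as a Gaussian risk.

\begin{lemma}\label{lem:SB}
Let $(\lambda,\tau)$ satisfy \eqref{LP}. For every polynomial $g$ there is a polynomial $q$ of the same degree with
\[
\E[g(\lambda)\mid\tau]=q(\tau),\qquad \Var(g(\lambda)\mid\tau)=\sum_{j\ge1}\gamma^jV_j^q(\tau).
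\]
For $g(\lambda)=\lambda$ one has $q(t)=t$.
\end{lemma}

\begin{proof}
The function $\chi$ is analytic at infinity with $\chi(\infty)=1$. So $\zeta:=z/\chi(z)$ is an analytic change of variable there. Put $g_\zeta(\lambda)=\chi/(z-\lambda)$ and $q_\zeta(t)=1/(\zeta-t)$. Then \eqref{LP} reads $\E[g_\zeta(\lambda)\mid\tau]=q_\zeta(\tau)$. Taking expectations gives
\[
\chi=1+\gamma\int\frac t{\zeta-t}\,dH,\qquad z=\zeta\chi=\zeta+\gamma\int t\,dH+\gamma\int\frac{t^2}{\zeta-t}\,dH .
\]
Let primes refer to a second point $\zeta'$, and let $I_k=\int t^kq_\zeta q_{\zeta'}\,dH$. Then
\[
\chi'-\chi=-\gamma(\zeta'-\zeta)I_1,\qquad z'-z=(\zeta'-\zeta)(1-\gamma I_2).
\]
By partial fractions,
\[
\E[g_\zeta g_{\zeta'}\mid\tau]=\frac{\chi'q_\zeta(\tau)-\chi q_{\zeta'}(\tau)}{z'-z}=q_\zeta(\tau)q_{\zeta'}(\tau)\Big(1-\tau\,\frac{\chi'-\chi}{z'-z}\Big).
\]
For large $|\zeta|$ and $|\zeta'|$ it follows that
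\[
\Cov(g_\zeta,g_{\zeta'}\mid\tau)=\sum_{j\ge1}\gamma^j\,\tau q_\zeta(\tau)q_{\zeta'}(\tau)\,I_2^{j-1}I_1 .
\]
Since $q_\zeta^{[j]}=\prod_{l=0}^jq_\zeta(t_l)$, the $j$th summand equals $\gamma^j\int q_\zeta^{[j]}q_{\zeta'}^{[j]}\prod_lt_{l-1}t_l\,dH(t_1)\cdots dH(t_j)$ at $t_0=\tau$.

Now $q_\zeta=\sum_kt^k\zeta^{-k-1}$. Likewise $g_\zeta=1/(\zeta-\lambda/\chi)=\sum_kg_k(\lambda)\zeta^{-k-1}$, where $g_k$ is a monic polynomial of degree $k$ and $g_1=\lambda$. Write $g=\sum_ka_kg_k$, set $q=\sum_ka_kt^k$, and compare coefficients.
\end{proof}

Together, Lemmas~\ref{lem:risk} and~\ref{lem:SB} say that, for large $m$, the matrix $q[U]$ performs under every admissible distribution at least as well as $g(S)$ does for Gaussian data at $\gamma=\kappa c$. This applies to all weighted quadratic losses. To reach the losses \eqref{loss} we combine several such matrices.

For an interval $J=[\alpha,\beta]$, let $\fold_J(x)$ equal $x$ on $J$, $2\beta-x$ on $[\beta,2\beta-\alpha]$, and $\alpha$ elsewhere. This map is $1$-Lipschitz, takes values in $J$, fixes $J$, and is constant outside a compact set. As usual, it acts on symmetric matrices through their eigenvalues.

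\begin{algorithm}[A shrinkage rule]\label{alg:rule}
The parameters are integers $m,K\ge1$ and $N_0\ge2$, rationals $s_k\ge0$ and $\omega_k>0$, and rational polynomials $q_k$ of degree at most $m$, for $k\le K$. Put $J=[1/N_0,N_0]$ and $J_k=\{1/(x+s_k):x\in J\}$.
\begin{enumerate}
\item Form $m$ blocks of size $\lfloor n/(m+1)\rfloor$ from the beginning of the sample.
\item Compute $M_k=\fold_{J_k}(q_k[U])$.
\item Return $A=\psi^{-1}\big(\sum_k\omega_kM_k^2\big)$, where $\psi(x)=\sum_k\omega_k(x+s_k)^{-2}$.
\end{enumerate}
\end{algorithm}

The spectrum of $\sum_k\omega_kM_k^2$ lies in $\psi(J)$. Hence $A$ is well defined and has its spectrum in $J$.

\begin{lemma}\label{lem:rule}
Assume (A), (K1) and (K2). For every $\eps>0$ there is a rule, not depending on $n$ or on the law, such that $\E L(A,B)\le R(H,\kappa c)+\eps+o(1)$.
\end{lemma}

\begin{proof}
Choose $J\supset f([\tau_-,\tau_+])$, and take $(\lambda,\tau)$ with $\gamma=\kappa c$. Let $d_s$ and $L_s$ be the losses generated by $\phi_s(x)=1/(x+s)$, so that
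\begin{equation}\label{ds}
d_s(x,y)=(y+s)\Big(\frac1{x+s}-\frac1{y+s}\Big)^2 .
\end{equation}
Fix $\eps'>0$. Discretize \eqref{phi}, noting that $s^3/(x+s)^3\to1$ as $s\to\infty$. This gives $\tilde\phi=\sum_k\omega_k\phi_{s_k}$ with rational parameters and $\phi''\le\tilde\phi''\le(1+\eps')\phi''$ on $J$. Its loss satisfies $d\le\tilde d\le(1+\eps')d$ on $J^2$.

Put $A_k=M_k^{-1}-s_kI$. Step 3 says that $\tilde\phi'(A)=\sum_k\omega_k\phi_{s_k}'(A_k)$. Therefore $\sum_k\omega_kL_{s_k}(A_k,B)-\tilde L(A,B)$ does not depend on $B$, and setting $B=A$ shows that it is nonnegative. Let $w_k=f+s_k$ and $h_k=1/w_k$. Folding moves no eigenvalue away from any point of $J_k$. By \eqref{loss} and \eqref{ds},
\[
L(A,B)\le\tilde L(A,B)\le\sum_k\omega_kL_{s_k}(A_k,B)\le\sum_k\omega_k\|q_k[U]-h_k(\Sigma)\|_{w_k}^2 .
\]

Since $\lambda$ is bounded, there is a polynomial $g$ so close to $1/(\delta+s_k)$ in mean square that
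\[
\E\big[w_k(\tau)(g(\lambda)-h_k(\tau))^2\big]\le\E\,d_{s_k}(\delta(\lambda),f(\tau))+\eps'/(K\omega_k).
\]
By Lemma~\ref{lem:SB}, the left side equals $\int w_k[(q-h_k)^2+\sum_j\gamma^jV_j^q]\,dH$ for some polynomial $q$. Take for $q_k$ a close rational approximation of $q$, and then take $m$ large. Lemma~\ref{lem:risk} yields
\[
\E L(A,B)\le\E\,\tilde d(\delta(\lambda),f(\tau))+2\eps'+o(1)\le(1+\eps')R(H,\kappa c)+2\eps'+o(1).\qedhere
\]
\end{proof}

\subsection{Adaptation and Robustness}\label{sec:adapt}

It remains to choose the rule from the data and to allow for a mean and for outliers. Say that two samples are \emph{$r$-neighbors} if one arises from the other by adding a common vector to all observations and then changing at most $r$ of them. Call a real statistic $T$ \emph{stable} if $|T|\le C$ and $T$ differs by at most $C\sqrt{(r+1)/n}$ between $r$-neighbors. Write $\mathbb X$ for the centered, uncorrupted sample.

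\begin{lemma}\label{lem:stable}
(a) Between $r$-neighbors, $\fold_J(q[U])$ changes by at most $C\sqrt{r+1}$ in Frobenius norm. The same holds for the output of a rule.

(b) For all $C,\eps>0$ there are $\eta>0$ and $n_0$ with the following property. Let $T$ be stable with constant $C$ and let $n\ge n_0$. With probability at least $1-e^{-\eta n}$, every sample $\tilde{\mathbb Y}$ that differs from $\mathbb Y$ in at most $\eta n$ observations satisfies $|T(\tilde{\mathbb Y})-\E T(\mathbb X)|\le\eps$.
\end{lemma}

\begin{proof}
(a) Each $S_b$ changes by a matrix of rank at most $2r+2$. So the two values $M,M'$ of $q[U]$ differ by rank at most $C(r+1)$. For any function $h$, in terms of the eigenpairs of $M$ and $M'$,
\begin{equation}\label{lip}
\|h(M)-h(M')\|_F^2=\sum_{k,l}|h(\alpha_k)-h(\alpha_l')|^2\langle u_k,u_l'\rangle^2 .
\end{equation}
Since $\fold_J$ is Lipschitz and constant outside a compact set,
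\[
|\fold_J(x)-\fold_J(y)|\le C\,|(x-i)^{-1}-(y-i)^{-1}|\qquad\text{for all }x,y\in\R .
\]
The matrix $(M-iI)^{-1}-(M'-iI)^{-1}$ has norm at most $2$ and rank at most $C(r+1)$. This proves the first claim. The second follows because, by \eqref{lip}, Lipschitz functions preserve such bounds.

(b) If a set has product measure at least $1/2$, a sample lies within Hamming distance $\beta n$ of it with probability at least $1-2e^{-\beta^2n/2}$ (McDiarmid, 1989). Apply this to $\{T\le t\}$ and $\{T\ge t\}$, where $t$ is a median of $T(\mathbb X)$. With probability at least $1-4e^{-\beta^2n/2}$, every $\tilde{\mathbb Y}$ within distance $\beta n$ of $\mathbb Y$ satisfies $|T(\tilde{\mathbb Y})-t|\le C\sqrt{2\beta+1/n}$. The same bound holds for $\mathbb X$. As $T$ is bounded,
\[
|t-\E T(\mathbb X)|\le C\sqrt{2\beta+1/n}+8Ce^{-\beta^2n/2}.
\]
Take $\beta$ small and $\eta=\beta^2/4$.
\end{proof}

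Let $\mathcal C_N$ be the finite set of rules in which all integer parameters, numerators and denominators are at most $N$ in absolute value. None of them uses the last $\lfloor n/(N+1)\rfloor$ observations.

\begin{algorithm}[U-NL at level $N$]\label{alg:unl}
A polynomial $q^*$ and a number $b^*$, depending only on $N$ and the loss, are specified in the proof below.
\begin{enumerate}
\item Compute the output $A$ of each rule in $\mathcal C_N$.
\item From the last $\lfloor n/(N+1)\rfloor$ observations, split into $\deg q^*$ blocks of equal size, compute $\hat B=\fold_{[-b^*,b^*]}(q^*[U])$.
\item Let $\hat A$ be the first output that maximizes $\Tr[\phi(A)+\phi'(A)(\hat B-A)]$. Return $\hat\Sigma=f(\hat A)$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Fix a loss \eqref{loss} and a sequence $r_n=o(n)$. There are levels $N(n)\to\infty$, depending on nothing else, for which U-NL is rotation-equivariant, takes $O((np^2+p^3)\log n)$ operations, and has the following property.

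Let (A) hold and let $\kappa\ge1$. Apply U-NL to a sample in which up to $r_n$ observations have been replaced by arbitrary vectors, chosen after seeing the data. Then, uniformly over $P\in\cP(\Lambda_p,\kappa)$ and over the replacements,
\[
\E L(\hat A,B)\le R(H,\kappa c)+o(1),
\]
and for every $\eps>0$ and all large $n$,
\[
\Pb\big\{L(\hat A,B)>R(H,\kappa c)+\eps\big\}\le e^{-r_n}.
\]
The same holds if \eqref{kurt} is replaced by (K1) and (K2).
\end{theorem}

\begin{proof}
Fix $N$. Consider all $n$, $p$ and laws such that $p/n$ and the eigenvalues of $\Sigma$ lie in $[1/N,N]$ and (K1) holds with $C_0=N$. For a rule $A\in\mathcal C_N$ put
\[
T_A:=p^{-1}\Tr[\phi'(A)(\hat B-B)].
\]
By \eqref{loss}, Step 3 minimizes $L(A,B)-T_A$.

On the sample $\mathbb X$, the matrices $A$ and $\hat B$ are independent. Also $|\fold_{[-b^*,b^*]}(x)-x|\le2x^2/b^*$. Hence
\[
|\E T_A(\mathbb X)|\le\max_{[1/N,N]}|\phi'|\cdot\Big(\max_{[1/N,N]}|q^*-f|+\frac2{b^*p}\,\E\|q^*[U]\|_F^2\Big).
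\]
By Lemma~\ref{lem:risk} we can choose first a nonconstant $q^*$ and then $b^*$ so that this is at most $1/(6N)$.

By Lemma~\ref{lem:stable}(a) and \eqref{lip}, both $T_A$ and $L(A,B)$ are stable, with constants depending only on $N$ and the loss. Apply part (b) with $\eps=1/(6N)$ and take a union bound over $\mathcal C_N$. We obtain $\eta_N>0$ and $n_N$ such that for $n\ge n_N$, with probability at least $1-e^{-\eta_Nn}$ and for all replacements of at most $\eta_Nn$ observations,
\begin{equation}\label{select}
L(\hat A,B)\le\min_{A\in\mathcal C_N}\E L(A(\mathbb X),B)+1/N .
\end{equation}

The loss is always at most some $C_N$. The algorithm takes at most $C_N(np^2+p^3)$ operations, counting $O(p^3)$ for an eigendecomposition and $O(1)$ for a scalar function. Enlarge $n_N$ so that $C_N\le\log n$ and $C_Ne^{-\eta_Nn}\le1/N$ for $n\ge n_N$. Let $N(n)$ be the largest $N\le n$ with $n\ge n_N$ and $\eta_Nn\ge r_n$. Such an $N$ exists for large $n$, and $N(n)\to\infty$ because $r_n=o(n)$.

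Under the hypotheses of the theorem, \eqref{select} eventually applies with $N=N(n)$, and $\mathcal C_{N(n)}$ eventually contains the rule of Lemma~\ref{lem:rule}. Both bounds follow. Every rule is rotation-equivariant and the criterion in Step 3 is invariant, so U-NL is equivariant as well.
\end{proof}

The last sentence of the theorem covers $Y=\mu+\Sigma^{1/2}\xi$, where $\xi$ has independent standardized entries with bounded fourth moments. In that model $\Var(x^\top Mx)=O(p)$, so (K2) holds with $\kappa=1$. Thus U-NL loses nothing against nonlinear shrinkage in the setting for which the latter was designed.

\subsection{Optimality}

We now show that no estimator improves on Theorem~\ref{thm:upper}, even one that knows $\Lambda_p$, $\kappa$ and $\mu$ and sees uncorrupted data.

\begin{theorem}\label{thm:lower}
Under (A), for every loss \eqref{loss} and every $\kappa\ge1$,
\[
\liminf_{n\to\infty}\ \inf_A\ \sup_{P\in\cP(\Lambda_p,\kappa)}\E L(A,B)\ge R(H,\kappa c),
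\]
where the infimum is over all estimators. The bound already holds over thinned Gaussian laws.
\end{theorem}

\begin{proof}
Let $\Sigma=O\,\mathrm{diag}(\Lambda_p)\,O^\top$ with $O$ Haar distributed, and draw thinned Gaussian data. This amounts to a Gaussian sample of binomial size $n'$, and $n'/n\to1/\kappa$ in probability. The loss is nonnegative. It therefore suffices to bound the Bayes risk for deterministic $n'$ with $p/n'\to\gamma=\kappa c$.

The posterior density of $O$ is proportional to $\exp(-\frac{n'}2\Tr\Sigma^{-1}S)$. The Bayes rule is $B^*=\E[B\mid S]$, because $\E[L(A,B)-L(B^*,B)\mid S]=L(A,B^*)\ge0$. By equivariance, $B^*$ commutes with every orthogonal matrix that commutes with $S$. So $B^*=\sum_ib_iu_iu_i^\top$, where the $u_i$ are the eigenvectors of $S$ and $b_i=b_j$ whenever $\lambda_i=\lambda_j$. All $b_i$ lie in $J=f([\tau_-,\tau_+])$.

Write matrices in the basis $(u_i)$. Let $\Omega=u_iu_j^\top-u_ju_i^\top$ and replace $O$ by $e^{\alpha\Omega}O$. At $\alpha=0$, the derivative of $B_{ij}$ is $B_{jj}-B_{ii}$, and that of $\Tr\Sigma^{-1}S$ is $2(\lambda_i-\lambda_j)(\Sigma^{-1})_{ij}$. Invariance of Haar measure gives
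\begin{equation}\label{SD}
b_j-b_i=n'(\lambda_i-\lambda_j)\,\E\big[B_{ij}(\Sigma^{-1})_{ij}\mid S\big].
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{budget}
\sum_{\lambda_i\ne\lambda_j}\frac{|b_i-b_j|}{|\lambda_i-\lambda_j|}\le n'\|B\|_F\|\Sigma^{-1}\|_F\le Cp^2 .
\end{equation}

We deduce that $b_i$ is close to a step function of $\lambda_i$. With probability tending to one, all $\lambda_i$ lie in a fixed bounded interval. Cover it by nested dyadic grids with cells of length $2^{-k}$, $k\ge0$, shifted so that no grid point is an atom of $\lambda$. Put
\[
D_k:=\frac{2^k}{p^2}\sum_{\text{cells of level }k}\ \sum_{\lambda_i,\lambda_j\in\text{cell}}|b_i-b_j| .
\]
For a given pair $(i,j)$, the sum of $2^k$ over the levels at which it shares a cell is at most $2/|\lambda_i-\lambda_j|$. So $\sum_kD_k\le C$ by \eqref{budget}. For any fixed $K$, some $k\le K$ thus has $D_k\le C/K$.

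Let $g$ equal the average of the $b_i$ on each cell of that level, and any value in $J$ on empty cells. The cells with at least $K^{-1/2}2^{-k}p$ eigenvalues contribute at most $K^{1/2}D_k$ to $p^{-1}\sum_i|b_i-g(\lambda_i)|$. The other cells contain at most $CK^{-1/2}p$ eigenvalues in total. Since $d$ is Lipschitz on $J^2$,
\[
L(B^*,B)\ge\int d(g(\lambda),f(\tau))\,d\Phi_p-CK^{-1/2}.
\]
The function $g$ is random, but it is $J$-valued and constant on each of the finitely many cells of level $K$. The integral converges in probability to $\E\,d(g(\lambda),f(\tau))$, uniformly over all such functions. By \eqref{R} this limit is at least $R(H,\gamma)$. Take expectations and let $K\to\infty$.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} prove \eqref{main}.

\subsection{Elliptical Distributions}

For elliptical data, normalizing the observations brings $\kappa$ down to one. This settles the estimation problem posed by Hediger et al.\ (2022) within framework (A).

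\begin{corollary}\label{cor:ell}
Let $Y=\rho\,\Sigma^{1/2}\xi$, where $\xi$ is uniform on the unit sphere, $\rho>0$ is arbitrary, and the dispersion matrix $\Sigma$ satisfies (A) and $\Tr\Sigma=p$. Under Frobenius loss, U-NL applied to the vectors $\sqrt p\,Y_t/\|Y_t\|$ has risk at most $R(H,c)+o(1)$. No estimator has a smaller limiting worst-case risk over elliptical laws with this spectrum.
\end{corollary}

\begin{proof}
The normalized vector has the law of $x=\sqrt p\,g/\|g\|$ with $g\sim N(0,\Sigma)$, and it is centered. All absolute moments of $p/\|g\|^2-1$ tend to zero. By H\"older's inequality, $\E\langle x,u\rangle^k=(1+o(1))\E\langle g,u\rangle^k$ for $k=2,4$, uniformly in $u$. Hence $\|\Cov(x)-\Sigma\|\to0$, and \eqref{kurt} holds with $1+o(1)$ in place of $\kappa$. This gives (K1) and (K2) with $\kappa=1$, and Theorem~\ref{thm:upper} applies. The lower bound is Theorem~\ref{thm:lower} with $\kappa=1$.
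\end{proof}

\section{Comparison with Stein's Class}\label{sec:stein}

One might hope to attain \eqref{main} by applying a better shrinkage function to $S=n^{-1}\sum_tY_tY_t^\top$. This fails even for the multivariate $t$ distribution. Let $Y=\sqrt W\,\Sigma^{1/2}g$, with $g\sim N(0,I)$ and an independent $W\sim(\nu-2)/\chi^2_\nu$, where $\nu>4$. Then \eqref{kurt} holds with $\kappa=(\nu-2)/(\nu-4)$. We take $\Sigma=I+(\theta-1)\Pi$, where $\Pi$ is a projection of rank $k=\lfloor\eps p\rfloor$. The limit $H$ has mass $1-\eps$ at $1$ and mass $\eps$ at $\theta$.

\begin{theorem}\label{thm:stein}
Fix $\nu>4$ and $c<1$, and use Frobenius loss. If $\theta$ is large enough and $\eps>0$ is small enough given $\theta$, then every estimator that is a function of $S$ satisfies
\[
\liminf_{n\to\infty}\ \sup_\Pi\ \frac1p\,\E\|\hat\Sigma-\Sigma\|_F^2\ \ge\ \frac{\eps(\theta-1)^2}4\ \ge\ \frac\theta{64\kappa c}\,R(H,\kappa c).
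\]
\end{theorem}

\begin{proof}
\emph{The second inequality.} Let $\gamma=\kappa c$, and assume $\eps\theta\le1$ and $\theta>2(1+\sqrt\gamma)^2$. By Lemma~\ref{lem:SB}, given $\tau=\theta$ the variable $\lambda$ has mean $\theta$ and variance $\gamma\theta\int t\,dH\le2\gamma\theta$. So $\Pb(\tau=\theta,\lambda\le\theta/2)\le8\gamma\eps/\theta$.

For Gaussian data, the compression of $S$ to the kernel of $\Pi$ has norm at most $(1+\sqrt\gamma)^2+o(1)$. By interlacing, $\Pb(\lambda>\theta/2)\le\eps=\Pb(\tau=\theta)$. Hence $\Pb(\tau=1,\lambda>\theta/2)\le8\gamma\eps/\theta$ as well. Thresholding $\lambda$ at $\theta/2$ in \eqref{R} gives $R(H,\gamma)\le16\gamma\eps(\theta-1)^2/\theta$.

\emph{The bulk of the spectrum.} Write the $p\times n$ data matrix as $\Sigma^{1/2}GD$, with $G$ standard Gaussian and $D=\mathrm{diag}(\sqrt{W_t})$. Put $M=GD^2G^\top/n$. The spectral distribution of $M$ converges to a limit whose Stieltjes transform $\mathfrak m$ solves
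\[
z=-\frac1{\mathfrak m}+\E\frac W{1+cW\mathfrak m}
\]
(Mar\v{c}enko and Pastur, 1967). Away from zero, $\mathfrak m$ extends continuously to the real line, and the limit has density $\operatorname{Im}\mathfrak m/\pi$ (Silverstein and Choi, 1995).

We claim that this density is positive at every $x>1$. Taking imaginary parts gives $\E|cW\mathfrak m/(1+cW\mathfrak m)|^2<c$ on the upper half-plane. Suppose that $\mathfrak m(x)$ is real. A negative value contradicts this bound by Fatou's lemma, since $W$ has a positive continuous density on $(0,\infty)$. If $\mathfrak m(x)=0$, the bound provides uniform integrability in $z\mathfrak m=-1+\E[W\mathfrak m/(1+cW\mathfrak m)]$, and we get $0=-1$. A positive value gives $x<\E W=1$. This proves the claim.

Let $\varrho>0$ be the minimum of the density on $[2,8\theta+2]$. The matrix $S-M$ has rank at most $2k$. So with probability tending to one,
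\begin{equation}\label{count}
\text{each subinterval of $[2,8\theta+2]$ of length $\eta$ contains at least $\varrho\eta p-5k$ eigenvalues of $S$.}
\end{equation}
Next, pick $w_0>0$ with $\Pb(W\ge w_0)>c$ and keep only the terms of $M$ with $W_t\ge w_0$. The standard bound on the smallest singular value of a Gaussian matrix shows that $\|M^{-1}\|\le C_1$ with probability tending to one, where $C_1$ depends only on $\nu$ and $c$.

\emph{The Bayes rule.} Let $\Pi$ be uniformly distributed, and reveal $D$ in addition to $S$. By equivariance, $\E[\Pi\mid S,D]=\sum_i\pi_iu_iu_i^\top$ with $0\le\pi_i\le1$ and $\sum_i\pi_i=k$. The Bayes risk is $(\theta-1)^2(k-\E\sum_i\pi_i^2)/p$. It suffices to show that $\E\sum_i\pi_i^2\le3k/4+o(p)$.

We have $\E\Tr(\Pi S)=k\theta$ and $\Tr(\Pi S^{-1})\le k\|M^{-1}\|/\theta$. For $\theta\ge16C_1$, Markov's inequality gives
\begin{equation}\label{outside}
\E\sum_{\lambda_i\notin[2,8\theta]}\pi_i\le k/4+o(p).
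\end{equation}

Write the data matrix as $\sqrt n\,S^{1/2}V$ with $VV^\top=I$. Given $(S,D)$, the pair $(\Pi,V)$ has density proportional to $\exp(-\frac n2\Tr[\Sigma^{-1}S^{1/2}VD^{-2}V^\top S^{1/2}])$ with respect to the uniform laws. Rotate $\Pi$ and $V$ together by $e^{\alpha\Omega}$, as in \eqref{SD}. In the trace, this amounts to moving $S^{1/2}$ with velocity $(\sqrt{\lambda_i}-\sqrt{\lambda_j})(u_iu_j^\top+u_ju_i^\top)$. With $\Xi:=\Sigma^{1/2}GG^\top\Sigma^{-1/2}/n$ we obtain
\[
\pi_j-\pi_i=n\big(\sqrt{\lambda_i}-\sqrt{\lambda_j}\big)\,\E\big[\Pi_{ij}\big(\lambda_i^{-1/2}\Xi_{ij}+\lambda_j^{-1/2}\Xi_{ji}\big)\mid S,D\big].
\]
Let $\mathcal I=\{i:\lambda_i\in[2,8\theta],\ \pi_i\ge1/4\}$, so that $|\mathcal I|\le4k$. By Cauchy--Schwarz,
\begin{equation}\label{budget2}
\sum_{i\in\mathcal I}\ \sum_{j:\lambda_j>\lambda_i}\frac{|\pi_i-\pi_j|}{\lambda_j-\lambda_i}\le n\|\Pi\|_F\sqrt{|\mathcal I|}\;\E\big[\|\Xi\|\mid S,D\big]\le2nk\,\E\big[\|\Xi\|\mid S,D\big],
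\end{equation}
and $\E\|\Xi\|\le5\sqrt\theta$ for large $n$.

At most $8k$ indices have $\pi_j\ge1/8$. Take $i\in\mathcal I$ and a dyadic $\eta\in[26\eps/\varrho,1]$. On the event \eqref{count}, the interval $(\lambda_i+\eta,\lambda_i+2\eta]$ contains at least $\varrho\eta p/2$ eigenvalues with $\pi_j<1/8$. They contribute at least $\varrho p/32$ to the inner sum in \eqref{budget2}. Summing over these disjoint intervals gives
\[
\E|\mathcal I|\le\frac{320\sqrt\theta\,nk}{\varrho p\log_2(\varrho/(26\eps))}+o(p).
\]
As $\varrho$ does not depend on $\eps$, this is at most $k/4+o(p)$ for small $\eps$. Finally,
\[
\sum_i\pi_i^2\le\sum_{\lambda_i\notin[2,8\theta]}\pi_i+k/4+|\mathcal I|,
\]
and \eqref{outside} completes the proof.
\end{proof}

The mechanism is simple. Large observations create spurious sample eigenvalues of the same size as the true factors, and the two sets of eigenvectors mix. No choice of eigenvalues can undo this mixing.

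\section{Conclusion}

Under a kurtosis bound alone, nonlinear shrinkage remains the exact benchmark for covariance matrix estimation once $n$ is replaced by $n/\kappa$. The thinned Gaussian is least favorable for every spectrum and for all the losses considered. The benchmark is attained adaptively and robustly by polynomials in the covariance matrices of disjoint blocks, and it is in general out of reach for functions of the sample covariance matrix.

These results are asymptotic and assume a bounded population spectrum. The level $N(n)$ grows slowly, we give no rate of convergence, and we have not tested U-NL numerically. A practical way to fit its polynomials, and exact constants for the operator norm or for strong factors, remain open.

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Abdalla, P. and Zhivotovskiy, N. (2022). Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. arXiv:2205.08494.
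\item Biane, P. (1997). Segal--Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems. \emph{J. Funct. Anal.} 144.
\item Bodnar, T., Derumigny, A. and Parolya, N. (2026). Higher-order nonlinear shrinkage estimation of large-dimensional covariance and precision matrices. arXiv:2612.04254.
\item Bun, J., Bouchaud, J.-P. and Potters, M. (2017). Cleaning large correlation matrices: tools from random matrix theory. \emph{Phys. Rep.} 666.
\item Couillet, R. and McKay, M. (2014). Large dimensional analysis and optimization of robust shrinkage covariance matrix estimators. \emph{J. Multivariate Anal.} 131.
\item Ding, J., Hopkins, S. and Steurer, D. (2020). Estimating rank-one spikes from heavy-tailed noise via self-avoiding walks. arXiv:2008.13735.
\item Elmerraji, J., Spall, J. and D\'iaz, M. (2026). High-dimensional regularization of the spatial sign covariance matrix for robust shape estimation. arXiv:2610.02633.
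\item Finner, H. (1992). A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20.
\item Hediger, S., N\"af, J. and Wolf, M. (2022). R-NL: covariance matrix estimation for elliptical distributions based on nonlinear shrinkage. arXiv:2210.14854.
\item Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.} 19.
\item Huber, P. (1964). Robust estimation of a location parameter. \emph{Ann. Math. Statist.} 35.
\item Karamikabir, H. and Arashi, M. (2026). Restricted nonlinear shrinkage of high-dimensional residual covariance matrices in multivariate regressions. arXiv:2607.20576.
\item Kong, W. and Valiant, G. (2017). Spectrum estimation from samples. \emph{Ann. Statist.} 45.
\item Ledoit, O. and P\'ech\'e, S. (2011). Eigenvectors of some large sample covariance matrix ensembles. \emph{Probab. Theory Related Fields} 151. arXiv:0911.3010.
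\item Ledoit, O. and Wolf, M. (2004). A well-conditioned estimator for large-dimensional covariance matrices. \emph{J. Multivariate Anal.} 88.
\item Ledoit, O. and Wolf, M. (2012). Nonlinear shrinkage estimation of large-dimensional covariance matrices. \emph{Ann. Statist.} 40.
\item Ledoit, O. and Wolf, M. (2018). Optimal estimation of a large-dimensional covariance matrix under Stein's loss. \emph{Bernoulli} 24.
\item Ledoit, O. and Wolf, M. (2022). Quadratic shrinkage for large covariance matrices. \emph{Bernoulli} 28.
\item Mar\v{c}enko, V. and Pastur, L. (1967). Distribution of eigenvalues for some sets of random matrices. \emph{Math. USSR-Sb.} 1.
\item McDiarmid, C. (1989). On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge University Press.
\item Mendelson, S. and Zhivotovskiy, N. (2020). Robust covariance estimation under $L_4$--$L_2$ norm equivalence. \emph{Ann. Statist.} 48.
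\item Oliveira, R. and Rico, Z. (2024). Improved covariance estimation: optimal robustness and sub-Gaussian guarantees under heavy tails. \emph{Ann. Statist.} 52.
\item Semerjian, G. (2024). Matrix denoising: Bayes-optimal estimators via low-degree polynomials. arXiv:2402.16719.
\item Silverstein, J. and Choi, S.-I. (1995). Analysis of the limiting spectral distribution of large dimensional random matrices. \emph{J. Multivariate Anal.} 54.
\item Stein, C. (1986). Lectures on the theory of estimation of many parameters. \emph{J. Soviet Math.} 34.
\item Tyler, D. (1987). A distribution-free $M$-estimator of multivariate scatter. \emph{Ann. Statist.} 15.
\item Yekutieli, D., Xiang, D., Wallin, J. and Bogdan, M. (2026). Hierarchical Bayesian estimation of covariance matrices. arXiv:2606.24751.
\end{list}

\end{document}
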